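# Macdonald positivity in superspace, and the conjectures of Knop and Lapointe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three conjectured extensions of the Macdonald positivity theorem: Knop's conjecture on composition Kostka functions (2004), the superspace conjecture of Blondeau-Fournier, Desrosiers, Lapointe and Mathieu (2011), and Lapointe's $m$-symmetric conjecture (2022). We write nonsymmetric Macdonald polynomials as exponential sums over a finite field with $1/t$ elements, and show that the Kostka coefficients are Frobenius traces of pure complexes.

## 1. Results

### Notation

Let $T_i=t+\frac{tx_i-x_{i+1}}{x_i-x_{i+1}}(s_i-1)$, and let $\operatorname{inv}\gamma=\#\{i<j:\gamma_i<\gamma_j\}$ for $\gamma\in\mathbb Z^N$. Put $H_\gamma=x^\gamma$ for weakly decreasing $\gamma$, and $H_{s_i\gamma}=T_iH_\gamma$ when $\gamma_i>\gamma_{i+1}$. Define
$$\langle H_\gamma,H_{\gamma'}\rangle_N=\delta_{\gamma\gamma'}\,t^{\operatorname{inv}\gamma}.$$

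Let $E_\eta$ be the monic nonsymmetric Macdonald polynomial in the conventions of [CL, L], so that $E_\eta|_{q=0}=H_\eta$. A *cell* of $\eta$ is a pair $s=(i,j)$ with $1\le j\le\eta_i$, and $j$ is its *level*. Put
$$\zeta_s=q^{\eta_i-j+1}t^{l(s)+1},\qquad l(s)=\#\{k<i:j\le\eta_k+1\le\eta_i\}+\#\{k>i:j\le\eta_k\le\eta_i\}.$$
The integral form $\mathcal E_\eta=\prod_s(1-\zeta_s)E_\eta$ lies in $\mathbb Z[q,t][x]$ [K1].

Let $X_{>c}=x_{c+1}+x_{c+2}+\cdots$ and $X=X_{>0}$. Let $R_m$ be the ring of series of bounded degree that are symmetric in $x_{m+1},x_{m+2},\dots$. Padding $\eta\in\mathbb N^M$ with zeros gives $\mathcal E_\eta\in R_M$. On $R_m$, let $f\mapsto\tilde f$ be the ring map that fixes $x_1,\dots,x_m$ and sends $p_k[X]$ to $p_k[X]/(1-t^k)$.

### Knop's conjecture

The elements $\mathbf M^\gamma=t^{-\operatorname{inv}\gamma/2}H_\gamma$ form the standard basis of the spherical module of the affine Hecke algebra. Let $\underline{\mathbf M}^\lambda\in\mathbf M^\lambda+\sum_\gamma t^{1/2}\mathbb Z[t^{1/2}]\mathbf M^\gamma$ be its Kazhdan–Lusztig basis.

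**Theorem A** (conjectured in [K2]). *For all compositions $\lambda,\eta$,*
$$\lim_{N\to\infty}\langle\underline{\mathbf M}^\lambda,\,t^{-\operatorname{inv}\eta/2}\mathcal E_\eta\rangle_N\in\mathbb N[q,t^{1/2}].$$

### Lapointe's conjecture

An $m$-partition $\Lambda=(a;\lambda)$ consists of $a\in\mathbb N^m$ and a partition $\lambda$. Its diagram is that of $a\cup\lambda$, with a circle labelled $i$ appended to a row of length $a_i$. Among equal rows, circled ones come first, in order of their labels.

The polynomial $P_\Lambda\in R_m$ is the monic $t$-symmetrization of $E_{(a,\lambda)}$ in $x_{m+1},x_{m+2},\dots$. Its integral form is $J_\Lambda=c_\Lambda P_\Lambda$, where $c_\Lambda=\prod(1-q^{\rm arm}t^{{\rm leg}+1})$ over all squares. The arm includes the circle ending the row, if any. The leg includes those circles below whose label is smaller than that circle's.

For $\Omega=(b;\mu)$, let $\nu=b\cup\mu$ and let $k_i$ be the number of circles in the first $i$ rows. If $b$ is weakly decreasing, put
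$$s^*_\Omega=\det\big(h_{\nu_i-i+j}[X+x_1+\dots+x_{k_i}]\big).$$
Extend this by $s^*_{(s_ib;\mu)}=T_is^*_{(b;\mu)}$ for $b_i>b_{i+1}$. Give $R_m=\mathbb Q(q,t)[x_1,\dots,x_m]\otimes\mathrm{Sym}[X]$ the product of $\langle\,,\rangle_m$ and the Hall form. The $m$-symmetric Schur functions $s_\Omega$ are the basis dual to $t^{-\operatorname{inv}b}s^*_\Omega$.

**Theorem B** (conjectured in [L]). *We have $\tilde J_\Lambda=\sum_\Omega K_{\Omega\Lambda}\,s_\Omega$ with $K_{\Omega\Lambda}\in\mathbb N[q,t]$.*

### The superspace conjecture

A superpartition is an $m$-partition with $a_1>\dots>a_m$. Identify a symmetric superpolynomial of fermionic degree $m$ with its coefficient of $\theta_1\cdots\theta_m$, and let $\mathcal A$ antisymmetrize $x_1,\dots,x_m$. By [BDLM2], the Macdonald superpolynomial is
$$P^{\rm sup}_\Lambda=(-1)^{\binom m2}\mathcal AP_{(a^{\rm rev};\lambda)}.$$
Up to a Vandermonde factor, this is the bisymmetric Macdonald polynomial of [CL]. To obtain $J_\Lambda^{\rm sup}$, multiply it by the factors of $c_\Lambda$ from the squares that do not have a circle in both their row and their column. Put $s^{\rm sup}_\Omega=P^{\rm sup}_\Omega|_{q=t=0}$.

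**Theorem C** (conjectured in [BDLM1]). *We have $\tilde J^{\rm sup}_\Lambda=\sum_\Omega K^{\rm sup}_{\Omega\Lambda}\,s^{\rm sup}_\Omega$ with $K^{\rm sup}_{\Omega\Lambda}\in\mathbb N[q,t]$.*

### Previous work

Each theorem contains Haiman's positivity theorem [H] (see also [GH]), which we do not use. The best earlier results I know are these.

- Knop [K2] proved that the limit in Theorem A is a Laurent polynomial. He identified it with a Kazhdan–Lusztig polynomial at $q=0$, and with Macdonald's Kostka function for partitions.
- Lapointe and Pena [LP] proved Theorem B at $t=1$ in 2026.
- Blondeau-Fournier, Lapointe and Mathieu [BLM] proved Theorem C in the stable range $|\Lambda|-\binom m2\le m$.

A different extension, the atom positivity conjecture of [BHMPS], was recently disproved [A].

Our expansion over marked cells comes from [K2] and [HHL]. Related point counts for symmetric functions appear in [Lu, Me, G]. Section 5 combines enhanced Springer theory, as in [FGT], with Watanabe's work on Schubert modules [W]. Section 6 uses a variant of Laumon's spaces of quasi-flags [La2]. The proofs are cohomological and do not give a tableau formula.

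## 2. Reduction to one pairing

Put $r_\eta(i)=\#\{k\le i:\eta_k\ge\eta_i\}+\#\{k>i:\eta_k>\eta_i\}$ and $\bar\eta_i=q^{\eta_i}t^{1-r_\eta(i)}$. Let $\rho=T_{N-1}\cdots T_1x_1$ and $\Phi\eta=(\eta_2,\dots,\eta_N,\eta_1+1)$. The Knop–Sahi recursions (see [L, §2]) are
$$\rho E_\eta=t^{r_\eta(1)-1}E_{\Phi\eta},\qquad tE_{s_i\eta}=\Big(T_i+\frac{1-t}{1-\delta}\Big)E_\eta,\tag{1}$$
where $\eta_i<\eta_{i+1}$ and $\delta=\bar\eta_{i+1}/\bar\eta_i$ in the second formula. This transposition changes only one $\zeta_s$, from $t\delta$ to $\delta$. Hence
$$\big((1-\delta)T_i+1-t\big)\mathcal E_\eta=t(1-t\delta)\,\mathcal E_{s_i\eta}.\tag{2}$$

Let $\mathsf T_u$ be the product of the operators $tT_i^{-1}$ along a reduced word of $u$. Let $\mathsf S_m$ be the idempotent $t$-symmetrizer in $x_{m+1},\dots,x_N$. Let $\operatorname{ct}_N(f)$ be the constant term of $f\nabla_N$, where
$$\nabla_N=\prod_{i<j\le N}\frac{1-x_i/x_j}{1-tx_i/x_j}$$
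is expanded in powers of $t$.

**Lemma 1.** *For Laurent polynomials $f,g$,*
$$\operatorname{ct}_N\big(f\,g(x_N^{-1},\dots,x_1^{-1})\big)=\langle f,\,t^{-\binom N2}T_{w_0}g\rangle_N.$$

*Proof.* On the left, the adjoints of $T_i$ and $x_1$ are $T_{N-i}$ and $x_N^{-1}$. Indeed, $\nabla_N(T_i-t)f$ is $(s_i-1)f$ times an $s_i$-invariant series.

For $\langle\,,\rangle_N$, the $T_i$ are self-adjoint, and $\rho^*=t^{N-1}\rho^{-1}$ by (1) at $q=0$. From $x_N=t^{1-N}\rho T_1\cdots T_{N-1}$ we get
$$T_{w_0}x_NT_{w_0}^{-1}=t^{1-N}T_1\cdots T_{N-1}\rho=(x_1^*)^{-1}.$$
So the right side has the same adjoints, and it suffices to treat $g=1$. That case holds because $\operatorname{ct}_N(T_if)=t\operatorname{ct}_N(f)$, and $\operatorname{ct}_N(x^\gamma)=\delta_{\gamma0}$ for weakly decreasing $\gamma$. ∎

Define a bilinear pairing on $R_M$ by
$$\big[\,p\cdot g[X],\ p'\cdot g'[X_{>M}]\,\big]=\operatorname{ct}_M\big(p(x)p'(x^{-1})\big)\,\big\langle g[X/(1-t)],g'\big\rangle_{\rm Hall},\tag{3}$$
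where $p,p'$ are polynomials in $x_1,\dots,x_M$. For $0\le t<1$,
$$[f,G]=\lim_{N\to\infty}\operatorname{ct}_N\big(f\,G(x^{-1})\big).\tag{4}$$
For $M=0$ this is Hall–Littlewood orthogonality. In general, apply that case to the variables $x_j$ with $j>M$. The adjoint of multiplication by the factors of $\nabla_N$ with $i\le M<j$ subtracts $x_1+\dots+x_M$ from the alphabet. It turns $g[X]$ into $g[X_{>M}]$, which proves (4). In particular, the pairing does not depend on $M$.

Call $G\in R_M$ of degree $n$ a *Schubert function* if, for some $N\ge M+n$ and some permutation $w$ with $w(1)<\dots<w(N-M)$,
$$G(x_1,\dots,x_N)=\mathfrak S_w(x_N,\dots,x_1,0,0,\dots).$$

**Theorem D.** *For every $\eta\in\mathbb N^M$, $u\in S_M$ and Schubert function $G\in R_M$, we have $[\mathsf T_u\mathcal E_\eta,G]\in\mathbb N[q,t]$.*

This is proved in Section 5. The Schubert functions we need are
$$G_\Omega=\det\big(h_{\nu_i-i+j}[X_{>m-k_i}]\big).$$
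By column strictness of flagged tableaux, $k_i$ may be replaced here by $\#\{j:b_j\ge\nu_i\}$. Let $b^+$ be the decreasing rearrangement of $b$. The unimodal composition $(0,\dots,0,\mu^{\rm rev},b^+)\in\mathbb N^N$ is the code of a vexillary permutation. So $G_\Omega$ is both the Schubert polynomial and the key polynomial of this code, in the variables $x_N,\dots,x_1$ [M, RS].

Let $\mathsf A=\sum_{u\in S_m}(-1)^{\ell(u)}\mathsf T_u$. If $\gamma_1,\dots,\gamma_m$ are distinct, put
$$\Pi_\gamma=\prod_{\substack{i<j\le m\\ \gamma_i>\gamma_j}}(1-t^{-1}\bar\gamma_i/\bar\gamma_j)\prod_{\substack{i<j\le m\\ \gamma_i<\gamma_j}}(t\bar\gamma_j/\bar\gamma_i-1).$$

**Proposition 2.** *Let $\Lambda=(a;\lambda)$.*

(a) *$K_{\Omega\Lambda}=[\mathsf T_u\mathcal E_{(a,\lambda)},G_\Omega]$ for some $u\in S_m$. So Theorem D implies Theorem B.*

(b) *If $\Lambda,\Omega$ are superpartitions and $\gamma=(a',\lambda)$, with $a'$ any rearrangement of $a$, then*
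$$K^{\rm sup}_{\Omega\Lambda}=(-1)^{\binom m2}\,[\mathsf A\mathcal E_\gamma,G_\Omega]\,/\,\Pi_\gamma .$$

*Proof.* We first show that $J_\Lambda=\lim_N\mathsf S_m\mathcal E_{(a,\lambda)}$. By (2), $t^{-\operatorname{inv}\beta}\mathsf S_m\mathcal E_{(a,\beta)}$ is the same for all rearrangements $\beta$ of $(\lambda,0^k)$. For increasing $\beta$, the normalization of [L, §4] reads
$$t^{-\operatorname{inv}\beta}\,\mathsf S_mE_{(a,\beta)}=\frac{(t;t)_k}{(t;t)_{k+\ell(\lambda)}}\,b_\lambda\,P_\Lambda,\qquad b_\lambda=\prod_{j\ge1}(t;t)_{m_j(\lambda)}.$$
Now compare $\prod_s(1-\zeta_s)$ for $(a,\beta)$ with $c_\Lambda$. The cells with $i\le m$ give the factors of the circled rows. For $i>m$, the cell $(i,j+1)$ gives the factor of the $j$th square of an uncircled row, while $\zeta_{(i,1)}\to0$ as $k\to\infty$. The last squares of the uncircled rows give $b_\lambda$. This proves the claim.

Since $\operatorname{ct}_N\circ\,\mathsf S_m=\operatorname{ct}_N$, it follows that $[\mathsf T_uJ_\Lambda,G_\Omega]=[\mathsf T_u\mathcal E_{(a,\lambda)},G_\Omega]$ for $u\in S_m$.

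(a) We have $t^{-\operatorname{inv}b}s^*_\Omega=\mathsf T_{u^{-1}}\,t^{-\binom m2}T_{w_0}s^*_{(b^+;\mu)}$ for some $u\in S_m$. Apply Lemma 1 with $N=m$, and then (3).

(b) By (2) and $\mathcal AT_i=-\mathcal A$, the quotient $\mathcal AJ_{(a';\lambda)}/\Pi_\gamma$ does not depend on $a'$. For increasing $a'$, the factors of $c_{(a';\lambda)}$ omitted from $J^{\rm sup}_\Lambda$ are exactly the $1-t\bar\gamma_j/\bar\gamma_i$ with $i<j\le m$. So this quotient is $J^{\rm sup}_\Lambda$.

Define $\beta_\Omega(g)$ by formula (3) for $[g,G_\Omega]$ with $M=m$, but omitting both $\nabla_m$ and the plethysm. This functional does not involve $t$. The standard identities
$$\mathsf A=\nabla_m^{-1}\mathcal A=\sum_u(-1)^{\ell(u)}t^{\binom m2-\ell(u)}T_u$$
give $\beta_\Omega(\mathcal A\tilde f)=[\mathsf Af,G_\Omega]$.

At $t=0$ we have $\mathsf A=(-1)^{\binom m2}T_{w_0}$, and the $H_\gamma$ are the Demazure atoms. Also $s^{\rm sup}_{(b';\mu')}=\mathcal A\sum_\beta H_{(b',\beta)}|_{t=0}$, summed over rearrangements $\beta$ of $(\mu',0,0,\dots)$. Atoms are dual to the key polynomials of the reversed indices under the left side of Lemma 1 at $t=0$ [FL]. Hence $\beta_\Omega(s^{\rm sup}_{\Omega'})=(-1)^{\binom m2}\delta_{\Omega\Omega'}$, and (b) follows. ∎

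## 3. Exponential sums

From now on $\mathbb F$ is a finite field, $t=1/|\mathbb F|$, and $\psi$ is a nontrivial additive character of $\mathbb F$. The parameter $q$ stays formal.

### The lattice model

We recall the Iwahori–Matsumoto model of the spherical module. Let $O=\mathbb F[[z]]$, and let $I\subset GL_N(O)$ consist of the matrices that are upper triangular modulo $z$. Put $\mathsf n(\gamma)=\sum_i(i-1)\gamma_i^+$. Identify $t^{\mathsf n(\gamma)}H_\gamma$ with the indicator function of the orbit of lattices $O_\gamma=I\,z^\gamma O^N$. Then:

- $\rho$ is translation by the matrix $\varepsilon_1\mapsto z\varepsilon_N$, $\varepsilon_i\mapsto\varepsilon_{i-1}$.
- $\mathsf T_u$ is translation by $u$, followed by averaging over $I$.
- $\mathsf S_c$ is averaging over $GL_{N-c}(\mathbb F)$.
- For weakly decreasing $\gamma$, multiplication by $x^\gamma$ is $t^{-\mathsf n(\gamma)}|O_\gamma|$ times translation by $z^\gamma$, followed by averaging over $I$.
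- $|O_\gamma|=t^{2\mathsf n(\gamma)+\operatorname{inv}\gamma-|\gamma|(N-1)}$. So in degree $n$, $\langle f,g\rangle_N=t^{n(N-1)}\sum_Lf(L)g(L)$.

Polynomials of degree $n$ correspond to functions on sublattices $L\subset O^N$ of colength $n$. Fix $V\cong\mathbb F^n$, with nilpotent cone $\mathcal N$. Such a lattice is the $GL(V)$-orbit of a tuple $(y,v_1,\dots,v_N)\in\mathcal N\times V^N$ whose vectors generate $V$ under $y$. Here $V=O^N/L$, the operator $y$ is $z$, and $v_i$ is the image of $\varepsilon_i$.

By Nakayama's lemma, two generating tuples with the same $y,v_1,\dots,v_M$ differ by an element of $GL_N(O)$ fixing $\varepsilon_1,\dots,\varepsilon_M$. Thus $f\in R_M$ of degree $n$ becomes a $GL(V)$-invariant function on $\mathcal N\times V^M$, independent of $N\ge M+n$.

### A formula for $\mathcal E_\eta$

Let $\eta\in\mathbb N^M$ have size $n$, and give $V$ a basis $\mathbf e_s$ indexed by its cells. Order all pairs of integers by
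$$(i,j)\prec(i',j')\iff j>j',\ \text{ or } j=j'\text{ and }i<i'.$$
Let $U\subset B\subset GL(V)$ be the unitriangular and triangular groups for this order. Let $V_{\preceq(i,j)}$ be the span of the $\mathbf e_s$ with $s\preceq(i,j)$. With the convention $y\mathbf e_{(i,0)}=v_i$, put
$$\mathfrak n_\eta=\{(y,v):\ y\mathbf e_{(i,j-1)}\in V_{\preceq(i,j)}\ \text{ for } i\le M,\ 1\le j\le\eta_i+1\}.$$
This is a $B$-stable linear space. For a cell $s=(i,j)$, let $\alpha_s$ be the coefficient of $\mathbf e_s$ in $y\mathbf e_{(i,j-1)}$. It is a $U$-invariant coordinate on $\mathfrak n_\eta$. Put
$$\phi_\eta=\prod_s\big(\mathbf 1_{\alpha_s=1}+\zeta_s\psi(\alpha_s)\big)\quad\text{on }\mathfrak n_\eta,$$
and $\phi_\eta=0$ elsewhere.

**Proposition 3.** *$t^{\mathsf n(\eta)}\mathcal E_\eta(p)=\sum_{g\in U\backslash GL(V)}\phi_\eta(gp)$.*

*Proof.* Write $F_\eta$ for the left side, and induct on $n$. Let $\eta_k$ be the last nonzero part, and let $\eta^*=(\eta_k-1,\eta_1,\dots,\eta_{k-1},0,\dots)$. The largest cell is $(k,1)$, and $\zeta:=\zeta_{(k,1)}=t^k\bar\eta_k$. The other cells correspond to those of $\eta^*$ by $(i,j)\mapsto(i+1,j)$ for $i<k$ and $(k,j)\mapsto(1,j-1)$. This bijection preserves $\prec$ and $\zeta_s$.

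By (1), $F_\eta=\mathcal I\rho F_{\eta^*}$, where
$$\mathcal I=(1-\zeta)\,\mathcal I_k\cdots\mathcal I_{N-1},\qquad \mathcal I_j=t^{-1}\Big(T_j+\frac{1-t}{1-t^{j-k}\zeta}\Big).$$
Descending induction on $k$ gives
$$\mathcal Ix_N=(1-\zeta)x_k+\zeta(t^{-1}-1)(x_{k+1}+\dots+x_N).\tag{5}$$

Let $\xi$ run over nonzero covectors killing $yV,v_1,\dots,v_{k-1}$. Let $F^\xi$ be the value of $F_{\eta^*}$ at the tuple $(y,yw,v_1,\dots,v_{k-1})$ in $\ker\xi$, where $w\notin\ker\xi$. By $I$-invariance it does not depend on $w$.

In degree one, $x_j$ is the indicator that the $j$th vector is the first nonzero one. The description of $\rho$ therefore gives
$$\rho F_{\eta^*}=\sum_{\xi\bmod\mathbb F^\times}F^\xi\cdot x_N\big(\xi(v_1),\dots,\xi(v_N)\big).$$
The operator $\mathcal I$ acts only on the last factor. By (5), it turns that factor into
$$\mathbf 1_{\xi(v_k)\ne0}+\zeta\sum_{c\in\mathbb F^\times}\psi(c\,\xi(v_k)).$$
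Hence $F_\eta=\sum_\xi\big(\mathbf 1_{\xi(v_k)=1}+\zeta\psi(\xi(v_k))\big)F^\xi$. The right side of the proposition satisfies the same recursion, with $\xi=\mathbf e^*_{(k,1)}\circ g$. ∎

For a $GL(V)$-invariant function $g$ on $\mathcal N\times V^M$, define
$$\textstyle\int_\eta g=t^{\binom n2+n(M-1)-\mathsf n(\eta)}\sum_{p\in\mathfrak n_\eta}\phi_\eta(p)g(p).$$
The proportion of generating tuples tends to $1$ as $N\to\infty$. So Proposition 3 gives
$$\lim_N\langle g,\mathcal E_\eta\rangle_N=\textstyle\int_\eta g\qquad(g\in R_M).\tag{6}$$
For large $N$, $\langle g,\mathcal E_\eta\rangle_N$ is a polynomial in $t^N$ with coefficients rational in $t$. Hence this real limit agrees with the $t$-adic limit of [K2].

### The pairing $[\,,]$

Let $G=\prod_{j=1}^re_{n_j}[X_{>c_j}]$, with $0\le c_1\le\dots\le c_r\le M$ and $\sum n_j=n$. For $(y,\xi)\in\mathcal N\times(V^*)^M$, let $\sigma_G(y,\xi)$ be $t^{-\sum\binom{n_j}2}$ times the number of partial flags $F$ in $V$ such that
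$$\dim F_j/F_{j-1}=n_j,\qquad yF_j\subset F_{j-1},\qquad \xi_i(F_j)=0\ \text{ if } c_j<i.$$
For $u\in S_M$, put $(\mathcal F_u\sigma)(y,v)=\sum_\xi\psi\big(\sum_i\xi_{u(i)}(v_i)\big)\sigma(y,\xi)$.

**Proposition 4.** *$[\mathsf T_u\mathcal E_\eta,G]=\int_\eta\mathcal F_u\sigma_G$.*

*Proof.* Fix a flag $F$ with steps $n_j$, and put $j(i)=\#\{j:c_j<i\}$. We claim that for $f\in R_M$,
$$[f,G]=\prod_j\frac{t^{\binom{n_j}2}}{(t;t)_{n_j}}\cdot\operatorname{avg}\{f(y,v):\ yF_j\subset F_{j-1},\ v_i\in F_{j(i)}\}.\tag{7}$$

Put $c=c_r$ and $k=n_r$, and write $G=G'e_k[X_{>c}]$. By (4), we may replace $f$ by $\lim\mathsf S_cf$, which is its average over $v_{c+1},v_{c+2},\dots$. So assume $f\in R_c$. With $\gamma=(0^{N-k},(-1)^k)$,
$$e_k(x_{c+1}^{-1},\dots,x_N^{-1})\,f=\binom{N-c}k_t\,\mathsf S_c(x^\gamma f).$$
By Lemma 1, only the values of this function on sublattices of $O^N$ contribute to its pairing with $G'$.

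At such a sublattice, given by a tuple $(y',v')$ in $F_{r-1}$, the value of $\mathsf S_c(x^\gamma f)$ is $t^{\binom k2}$ times an average of the values $f(y,v'_1,\dots,v'_c)$. Here $y$ extends $y'$ by sending $k$ new basis vectors to $v'_{N-k+1},\dots,v'_N$. The average is over all completions of $v'_1,\dots,v'_c$ to a generating tuple.

As $N\to\infty$, these $k$ vectors become uniformly distributed in $F_{r-1}$, and the binomial coefficient tends to $1/(t;t)_k$. Induction on $r$ proves (7).

The conditions in (7) are invariant under triangular changes of the $v_i$. So in (7) we may replace $\mathsf T_u\mathcal E_\eta$ by $\mathcal E_\eta(y,v_{u(1)},\dots,v_{u(M)})$. Now average over $F$ and insert Proposition 3. The result follows from $|GL_k(\mathbb F)|=t^{-k^2}(t;t)_k$ and
$$t^{\dim F'}\mathbf 1_{v\in F'}=t^n\sum_{\xi\perp F'}\psi(\xi(v)).\qquad∎$$

## 4. Purity, and the proof of Theorem A

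We use $\bar{\mathbb Q}_\ell$-sheaves as in [BBD]. A complex is *pure* if it is pure of weight $0$, that is, if each ${}^pH^i$ is pure of weight $i$. Purity is preserved by extensions, direct summands, smooth pullback and proper pushforward. It is also preserved by $[2k](k)$, which multiplies traces by $t^k$.

Functions are always considered over all finite extensions of $\mathbb F$. A trace function then determines a class in the Grothendieck group [La1]. We call a function *pure* if it is the trace function of a pure complex.

**Lemma 5.** *If $R\in\mathbb Q(t)$ is a pure function on a point, then $R\in\mathbb N[t^{\pm1}]$.*

*Proof.* Write $R=R_1/R_2$ with $R_1,R_2\in\mathbb Z[t]$. Let $\chi\in\mathbb Z[\bar{\mathbb Q}_\ell^\times]$ be the signed sum of the Frobenius eigenvalues. By independence of characters, $R_2(t)\chi=R_1(t)$ in this group ring. The ring is free over $\mathbb Z[t^{\pm1}]$ on coset representatives, so $\chi\in\mathbb Z[t^{\pm1}]$. By purity, $t^{-k}$ can occur only in the even degree $2k$. ∎

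We prove the basic purity statement in families. Theorems A and D need only the case $m=0$ of what follows.

Fix $0\le m\le M$. Let $V_0=\mathbb F^m$, and let $V_j=\langle\mathbf e_{(i,j)}:i\le m\rangle$ for $j\ge1$. Put
$$Y=\prod_{j\ge1}\operatorname{Hom}(V_{j-1},V_j),\qquad \mathsf L=\prod_{j\ge1}GL(V_j).$$
Define $\mathfrak p\supset\mathfrak n_\eta$ by the weaker conditions $y\mathbf e_{(i,j-1)}\in V_{\preceq(\max(i,m),j)}$. Let $\mathrm{pr}:\mathfrak p\to Y$ be the coordinate projection. Then $\mathfrak n_\eta=\mathrm{pr}^{-1}(Y^+)$, where $Y^+$ consists of the tuples of upper triangular maps.

Call a cell $(i,j)$ *inner* if $i\le m$, and *outer* otherwise. For a set $S$ of outer cells, put
$$A_S=\{p\in\mathfrak p:\alpha_s=1\text{ for outer }s\notin S\},\qquad \ell_S=\sum_{s\in S}\alpha_s,\qquad\zeta^S=\prod_{s\in S}\zeta_s .$$
Both $A_S$ and $\ell_S$ are invariant under the group $\Gamma=\mathsf LU$ and under $GL(V_0)$, and $\mathrm{pr}$ is equivariant. Define
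$$\Theta_S(\mathcal K)=\mathrm{pr}_!\big(\mathcal K|_{A_S}\otimes\ell_S^*\mathcal L_\psi\big),$$
where $\mathcal L_\psi$ is the Artin–Schreier sheaf. We use the same notation for functions. Up to a power of $t$ independent of $g$,
$$\int_\eta g=\sum_S\zeta^S\sum_{\mathbf y\in Y^+}\ \prod_{s\text{ inner}}\big(\mathbf 1_{\alpha_s=1}+\zeta_s\psi(\alpha_s)\big)\cdot\Theta_S(g)(\mathbf y).\tag{8}$$
For $m=0$, the space $Y$ is a point, and the right side is $\sum_S\zeta^S\Theta_S(g)$.

Let $\mathfrak w\subset\operatorname{Lie}U\times V^M$ be a $B$-stable coordinate subspace. Let $\mathcal K_{\mathfrak w}$ be the pushforward of $\bar{\mathbb Q}_\ell$ under $GL(V)\times^B\mathfrak w\to\mathcal N\times V^M$.

**Lemma 6.** *The complex $\Theta_S(\mathcal K_{\mathfrak w})$ is pure.*

*Proof.* Write $\Gamma=\mathsf L\ltimes U'$ with $U'$ unipotent, and stratify $GL(V)/B$ by $\Gamma$-orbits. Each orbit contains a coordinate flag $wB$. Its stabilizer is $B_w\ltimes U'_w$, where $B_w$ is a Borel subgroup of $\mathsf L$ and $U'/U'_w$ is an affine space. The corresponding stratum over $A_S$ is
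$$\Gamma\times^{B_wU'_w}(A_S\cap w\mathfrak w).$$

All the conditions defining $A_S\cap w\mathfrak w$ concern single coordinates. So this set is either empty or a product $Y_w\times A'$. Here $Y_w\subset Y$ is a $B_w$-stable subspace, $A'$ is an affine space, and $\ell_S$ is a sum of coordinates on $A'$. The stratum is therefore a locally trivial bundle over $\mathsf L\times^{B_w}Y_w$, with fibre $U'/U'_w\times A'$.

If $\ell_S\ne0$ on $A'$, the stratum contributes zero. Otherwise it contributes the pushforward of some $\bar{\mathbb Q}_\ell[-2k](-k)$ under $\mathsf L\times^{B_w}Y_w\to Y$. This map is proper and its source is smooth. So $\Theta_S(\mathcal K_{\mathfrak w})$ is an iterated extension of pure complexes. ∎

**Proof of Theorem A.** We may assume $|\lambda|=|\eta|=n$. Choose $M$ with $\lambda,\eta\in\mathbb N^M$, and take $m=0$. Regard $\mathfrak w=\mathfrak n_\lambda$ as a subspace for the same $V$, by matching the two ordered bases.

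By Proposition 3 at $q=0$, the dense open part of $GL(V)\times^B\mathfrak n_\lambda$ on which all $\alpha_s\ne0$ maps bijectively onto the tuples representing $O_\lambda$. Let $\mathrm{IC}$ be the intersection complex of the closure of this set, normalized to be generically $\bar{\mathbb Q}_\ell$.

By the decomposition theorem, each $H^i\Theta_S(\mathrm{IC})$ is a Frobenius-equivariant subquotient of $H^i\Theta_S(\mathcal K_{\mathfrak w})$. Hence $\Theta_S(\mathrm{IC})$ is pure, by Lemma 6.

The space of generating $N$-tuples is smooth over both $\mathcal N\times V^M$ and the variety of sublattices. So by [KL], the trace function of $\mathrm{IC}$ is $t^{\mathsf n(\lambda)+\operatorname{inv}\lambda/2}\,\underline{\mathbf M}^\lambda$. Now (6), (8) and Lemma 5 show that Knop's function lies in $\mathbb N[q,t^{\pm1/2}]$.

It remains to exclude negative powers of $\tau=t^{1/2}$. Put $\hat E_\eta=\tau^{-\operatorname{inv}\eta}E_\eta$. Let $D(\gamma,\eta)$ be the number of pairs of indices that $r_\gamma$ and $r_\eta$ order differently. It suffices to show that *the coefficient of $\mathbf M^\gamma$ in $\hat E_\eta$ lies in $\tau^{D(\gamma,\eta)}\mathbb Z[q][[\tau]]$.*

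We induct using (1). The operator $\tau^{1-N}\rho$ sends $\hat E_\eta$ to $\hat E_{\Phi\eta}$ and $\mathbf M^\gamma$ to $\mathbf M^{\Phi\gamma}$, and $\Phi$ preserves $D$. For $\eta_i<\eta_{i+1}$, put $d=r_\eta(i)-r_\eta(i+1)\ge1$. Then
$$\hat E_{s_i\eta}=(\tau T_i^{-1}+\kappa)\hat E_\eta,\qquad\kappa=\frac{(1-t)\delta}{\tau(1-\delta)}\in\tau^{2d-1}\mathbb Z[q][[\tau]].$$
Applying this operator to $\mathbf M^\gamma$ produces three kinds of terms, and each respects the bound:

- $\kappa\mathbf M^\gamma$. Use $D(\eta,s_i\eta)=2d-1$ and the triangle inequality.
- $\mathbf M^{s_i\gamma}$, when $\gamma_i\ne\gamma_{i+1}$. Here $D(s_i\gamma,s_i\eta)=D(\gamma,\eta)$.
- An element of $\tau^{-1}\mathbb Z[\tau]\mathbf M^\gamma$, when $\gamma_i\ge\gamma_{i+1}$. Here the pair $(i,i+1)$ is ordered differently by $r_\gamma$ and $r_\eta$, so $D(\gamma,s_i\eta)\le D(\gamma,\eta)-1$. ∎

## 5. Schubert functions, and the proof of Theorems D and B

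A Schubert function is a *signed* sum of products of elementary symmetric functions. We lift this sum to a complex, and show that it has homology in only one degree.

### Polynomial functors

Let $\mathcal M_n$ be the category of polynomial functors of degree $n$, over $\bar{\mathbb Q}_\ell$, in a filtered vector space $W_0\supset\dots\supset W_M$. By Schur–Weyl duality, it is the category of finite-dimensional modules over $A^{\otimes n}\rtimes S_n$, where $A$ is the path algebra of a linear quiver with $M+1$ vertices. This gives the following facts.

- It has finite global dimension.
- Its projectives are the summands of direct sums of the $W_{\mathbf c}=W_{c_1}\otimes\dots\otimes W_{c_n}$, with $c_1\le\dots\le c_n$.
- $\operatorname{Hom}(W_{\mathbf c},W_{\mathbf c'})$ has a basis of *admissible* permutations: those $w$ with $c'_{w(j)}\le c_j$ for all $j$.
- Its simple objects are the products of Schur functors $\bigotimes_{c=1}^M\mathbb S_{\lambda^c}(W_{c-1}/W_c)\otimes\mathbb S_\mu(W_M)$.

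Let $X_{\mathbf c}$ be the variety of triples $(y,\xi,F)$, where $y\in\operatorname{End}V$, $\xi\in(V^*)^M$, and $F$ is a $y$-stable complete flag with $\xi_i(F_j)=0$ whenever $c_j<i$. Let $\mathcal S(W_{\mathbf c})$ be the pushforward of $\bar{\mathbb Q}_\ell$ under $(y,\xi,F)\mapsto(y,\xi)$.

**Lemma 7.** *The assignment $\mathcal S$ extends to an additive functor on projectives, with the following properties.*

(a) *For nilpotent $y$, the trace function of $\mathcal S(\bigotimes_j\Lambda^{n_j}W_{c_j})$ is $\sigma_G$, where $G=\prod_je_{n_j}[X_{>c_j}]$.*

(b) *Let $\mathsf P=W_{\mathbf c'}$ have degree $n-2$. On the locus $C$ where $y$ is nilpotent and all $\xi_iy=0$, the natural maps*
$$\mathcal S(\mathrm{Sym}^2W_c\otimes\mathsf P)\to\mathcal S(W_{c-1}\otimes W_c\otimes\mathsf P)\to\mathcal S(\Lambda^2W_{c-1}\otimes\mathsf P)$$
*extend to a distinguished triangle.*

*Proof.* The variety $X_{\mathbf c}$ is smooth of dimension $n^2+\sum c_j$. So $\operatorname{Hom}(\mathcal S(W_{\mathbf c}),\mathcal S(W_{\mathbf c'}))$ is the Borel–Moore homology of the fibre product of $X_{\mathbf c}$ and $X_{\mathbf c'}$, in degree $2\dim X_{\mathbf c'}$ [CG, §8.6].

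Stratify the fibre product by the relative position $w$ of the two flags. The strata are vector bundles over $GL(V)$-orbits, of total dimension $n^2+\sum_j\min(c_j,c'_{w(j)})$. This is at most $\dim X_{\mathbf c'}$, with equality exactly when $w$ is admissible. Every stratum meets the locus where $y$ is regular semisimple. Hence negative Ext groups vanish, and restriction to that locus is a bijection on Hom groups.

On that locus, a stable flag is an ordering of the eigenlines. An admissible $w$ reorders them and gives a closed embedding of $X_{\mathbf c'}$ in $X_{\mathbf c}$. The resulting restriction maps extend uniquely, are defined over $\mathbb F$, and respect composition. This defines the functor.

On a block of equal $c_j$, the symmetric group acts by the Springer action for the corresponding subquotient of the flag, since the two actions agree generically. On the nilpotent cone of $\mathfrak{gl}_k$, the invariant part of the Springer sheaf is constant. Its sign part is $\bar{\mathbb Q}_\ell[-2\binom k2](-\binom k2)$, supported at $0$ [BM]. This proves (a).

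For (b), place the two new factors in adjacent positions $k,k+1$, directly after the factors of $\mathsf P$ with index less than $c$. First push forward along the map that forgets $F_k$. Both maps in (b) are already defined at this stage, by restriction and the Springer action.

The covector $\xi_c$ descends to the plane $F_{k+1}/F_{k-1}$. The fibre for the middle term is the set of $y$-stable lines in this plane that are killed by $\xi_c$. Over $C$ this is a single point, unless $y$ and $\xi_c$ both vanish on the plane, in which case it is $\mathbb P^1$. The first and third terms are the $H^0$ and the $H^2[-2]$ of these fibres. So the sequence is the pushforward of a truncation triangle. ∎

If $G$ is given as an integer combination of products $\prod e_{n_j}[X_{>c_j}]$, define $\sigma_G$ by the same combination. Proposition 4 remains valid. Let $B_m\subset GL(V_0)$ be the upper triangular group.

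**Proposition 8.** *A Schubert function $G$ has such an expression for which every $\Theta_S(\mathcal F_u\sigma_G)$ is pure. The pure complex can be chosen as a direct sum of shifted perverse sheaves, which are $B_m\times\mathsf L$-equivariant if $u=1$.*

*Proof.* Let $\mathcal F_u$ also denote the unshifted Fourier–Deligne transform. For a projective $\mathsf P$, put
$$\mathsf H^i(\mathsf P)={}^pH^i\,\Theta_S\mathcal F_u\mathcal S(\mathsf P).$$
Over $\mathcal N$, the complex $\mathcal F_u\mathcal S(W_{\mathbf c})$ has the form $\mathcal K_{\mathfrak w}[-2k](-k)$. By Lemma 6, $\mathsf H^i(\mathsf P)$ is pure of weight $i$. For $u=1$ it is $B_m\times\mathsf L$-equivariant.

For $\mathsf Z\in\mathcal M_n$, let $L_k\mathsf H^i(\mathsf Z)$ be the $k$th homology of $\mathsf H^i$ applied to a projective resolution of $\mathsf Z$. These sheaves inherit purity and equivariance.

*Step 1: all $L_k\mathsf H^i$ vanish on simple objects in which some $\lambda^c$ has at least two rows.*

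Let $V'$ be the span of the cells of level at least $2$. On $A_S$, the operator $y$ is nilpotent with image in $V'$. Translating the $v_i$ by $V'$ preserves $A_S$, $\ell_S$ and $\mathrm{pr}$. Integrating along these translations kills the contribution of every $\xi$ that is nonzero on $V'$. So $\Theta_S\mathcal F_u$ factors through restriction to $C$.

Apply it to the triangle of Lemma 7(b). The connecting maps in perverse cohomology vanish, because they join different weights. So $\mathsf H^i$ sends the three terms to a short exact sequence.

Those three terms form a projective resolution of $\Lambda^2(W_{c-1}/W_c)\otimes\mathsf P$. Hence all $L_k\mathsf H^i$ vanish on this object. By resolving $\mathsf Z'$, they also vanish on $\Lambda^2(W_{c-1}/W_c)\otimes\mathsf Z'$ for every $\mathsf Z'\in\mathcal M_{n-2}$. By Pieri's rule, the simple objects in question are summands of these.

*Step 2: passage to representations.*

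Evaluate functors on the flag $W_c=\langle\varepsilon_{c+1},\dots,\varepsilon_N\rangle$, where $N\ge M+n$. Let $\mathsf G$ be its stabilizer in $GL_N$. Evaluation is tensoring with the projective module $(\bigoplus_cW_c)^{\otimes n}$, whose endomorphism algebra is $((\operatorname{Lie}\mathsf G)^{\otimes n})^{S_n}$. So it is a Serre quotient functor onto the polynomial $\mathsf G$-modules of degree $n$.

Each $W_{c-1}/W_c$ is now a line, so the kernel is generated by the simple objects of Step 1. Thus the $L_k\mathsf H^i$, with their long exact sequences, descend to polynomial $\mathsf G$-modules.

*Step 3: Schubert modules.*

The Kraśkiewicz–Pragacz module $\mathrm{KP}_w$ is a module for the upper triangular Lie algebra $\mathfrak b$, with character $\mathfrak S_w$. Let $K^j$ be the span of the first $j$ basis vectors, and let $l_i=\#\{j<i:w(j)>w(i)\}$. Watanabe [W, Lemma 4.2] proved that there is an exact sequence
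$$0\to\mathrm{KP}_w\to\textstyle\bigotimes_i\Lambda^{l_i}K^{i-1}\to\mathsf Q_w\to0\tag{9}$$
in which $\mathsf Q_w$ is filtered by modules $\mathrm{KP}_{w'}$.

Keep only the weight spaces supported in the first $N$ coordinates; this operation is exact. Name the basis $\varepsilon_N,\dots,\varepsilon_1$. Suppose that $\ell(w)=n$ and $w(1)<\dots<w(N-M)$. Then the middle term of (9) is the evaluation of a projective object of $\mathcal M_n$.

Before truncation, its character is symmetric in the first $N-M$ variables. So each $w'$ satisfies the same conditions as $w$. A $\mathfrak b$-submodule of a $\mathsf G$-module whose character has this symmetry is a $\mathsf G$-submodule, by the Lefschetz decomposition for each simple $\mathfrak{sl}_2$. So the truncated sequence and filtration consist of $\mathsf G$-modules.

It follows that $L_k\mathsf H^i(\mathrm{KP}_w)\cong L_{k+1}\mathsf H^i(\mathsf Q_w)$ for $k\ge1$. Use descending induction on $k$, for all such $w$ at once, starting above the global dimension. This gives $L_k\mathsf H^i(\mathrm{KP}_w)=0$ for all $k\ge1$.

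Finally, lift the module with character $G$ to $\mathcal M_n$, and expand its class in the basis $[\bigotimes\Lambda^{n_j}W_{c_j}]$ of the Grothendieck group. For this expression of $G$, the function $\Theta_S(\mathcal F_u\sigma_G)$ is the trace of the pure complex $\bigoplus_iL_0\mathsf H^i(\mathrm{KP}_w)[-i]$. ∎

**Proof of Theorem D.** Take $m=0$. Propositions 4 and 8, formula (8) and Lemma 5 give $[\mathsf T_u\mathcal E_\eta,G]\in\mathbb N[q,t^{\pm1}]$. The series $\mathsf T_u\mathcal E_\eta$ has coefficients in $\mathbb Z[q,t]$, so (3) shows that there is no pole at $t=0$. ∎

Theorem B follows by Proposition 2(a).

## 6. Proof of Theorem C

We may assume $m\ge2$, since otherwise Proposition 2(b) and Theorem D suffice.

### Polynomiality

By Proposition 2(b) and Theorem D, the reduced denominator of $K^{\rm sup}_{\Omega\Lambda}$ divides $\Pi_\gamma$ for every rearrangement $a'$ of $a$. Each $\Pi_\gamma$ is a product of factors $\pm(1-q^it^j)$ with $i\ge1$ and $j\ge0$. So a nonconstant denominator would vanish at some complex point with $t=1/2$ and $q\ne0$.

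Rearranging $a$ permutes $\bar\gamma_1,\dots,\bar\gamma_m$. Choose $a'$ so that $|\bar\gamma_1|\ge\dots\ge|\bar\gamma_m|$ at this point. Then $\bar\gamma_i\ne t\bar\gamma_j$ for all $i<j$, so $\Pi_\gamma\ne0$ there. This is a contradiction.

Thus $K^{\rm sup}_{\Omega\Lambda}$ is a polynomial. By Lemma 5, it remains to show that its coefficient of each power of $q$ is pure.

### Reformulation

Let $\eta=(a,\lambda)$ with $a_1>\dots>a_m$, and use Section 4 with this $m$. From now on, $s$ ranges over inner cells.

Put $h=a_1$ and $d_j=\dim V_j$, so that $d_{j-1}-d_j\in\{0,1\}$ and $d_h=1$. Call a level $1\le j\le h$, and its cells, *stationary* if $d_j=d_{j-1}$, and *dropping* otherwise. The dropping cells are $s=(i,a_k+1)$ with $i<k\le m$, and for these $\zeta_s=\bar\eta_i/\bar\eta_k$. So
$$\Pi_\eta=\prod_{s\text{ dropping}}(1-\zeta_s/t).$$

Fix a set $S$ of outer cells. Let $\Theta=\Theta_S(\mathcal F_1\sigma_{G_\Omega})$, and let $\mathcal K$ be the pure equivariant complex on $Y$ that Proposition 8 provides for it. For $\alpha=(\alpha_s)$, put
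$$\Xi(\alpha)=(-1)^{\binom m2}\sum_{u\in S_m}(-1)^{\ell(u)}\operatorname{avg}\{\Theta(u\mathbf y):\ \mathbf y\in Y^+\text{ with diagonal entries }\alpha\},$$
where $u$ acts on $V_0$. By torus invariance, $\Xi(\alpha)$ depends only on which $\alpha_s$ vanish. So we can write
$$\Xi=\sum_Z\Xi_Z\prod_{s\in Z}\mathbf 1_{\alpha_s=0},$$
with $Z$ running over sets of inner cells.

Summation against $\mathbf 1_{\alpha_s=1}+\zeta_s\psi(\alpha_s)$ sends $1$ to $1$, and $\mathbf 1_{\alpha_s=0}$ to $\zeta_s$. By Propositions 2(b) and 4 and formula (8), $K^{\rm sup}_{\Omega\Lambda}$ is a power of $t$ times $\sum_S\zeta^S\mathcal W_S$, where
$$\mathcal W_S=\Pi_\eta^{-1}\sum_Z\Xi_Z\,\zeta^Z.\tag{10}$$
We show that every coefficient of this power series in $q$ is pure.

### Step 1: a smooth map from a projective variety

For $\mathbf k\in\mathbb N^h$, let $Q_{\mathbf k}$ be the projective scheme that parametrizes:

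- subsheaves $\mathcal U_h\subset\dots\subset\mathcal U_1\subset\mathcal U_0=V_0^*\otimes\mathcal O$ on $\mathbb P^1$, where $\mathcal U_j$ has rank $d_j$ and degree $-k_j$, with inclusions $\iota_j:\mathcal U_j\to\mathcal U_{j-1}$;
- complete flags $F^j$ in the fibres $\mathcal U_j|_\infty$, for $0\le j\le h$, such that $\iota_j(F^j_i)\subset F^{j-1}_i$.

Dualizing the fibres at $0$ gives a map $\mathrm{ev}:Q_{\mathbf k}\to[Y/\mathsf L]$. We claim that it is smooth.

Add trivializations at $0$. Let $\mathcal H_{jj'}$ be the sheaf of maps $\mathcal U_j\to\mathcal U_{j'}$ that respect the flags at $\infty$ and vanish at $0$. Over a small extension, the bundles lift together with their flags and trivializations, and the lifts form a torsor under $\bigoplus_{j\ge0}H^1(\mathcal H_{jj})$. We may include $j=0$, because a lift of the trivial bundle is trivial and is rigidified by its trivialization at $0$.

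The obstruction to lifting the $\iota_j$, with prescribed values at $0$, lies in $\bigoplus_{j\ge1}H^1(\mathcal H_{j,j-1})$. Changing the lift of the bundles changes it through the sheaf map
$$(\phi_j)\mapsto(\iota_j\phi_j-\phi_{j-1}\iota_j).$$
This map is generically surjective, since the $\iota_j$ are generically injective. On a curve it is therefore surjective on $H^1$. This proves the claim, so $\mathrm{ev}^*\mathcal K$ is pure.

### Step 2: a pure function of divisors

Let $Q^\circ_{\mathbf k}$ be the open set where $\iota_j$ is invertible at $\infty$ for all stationary $j$. For such $j$, let $D_j(z)$ be the monic polynomial defining the divisor of $\det\iota_j$. Let $\mathbb A_{\mathbf k}$ be the affine space of such tuples $D$. The map
$$(D,F^0):Q_{\mathbf k}^\circ\to\mathbb A_{\mathbf k}\times\mathrm{Fl}(V_0^*)$$
is proper. So the pushforward of $\mathrm{ev}^*\mathcal K$ is pure and $B_m$-equivariant.

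Its simple perverse constituents have the form $\mathcal G\boxtimes\mathrm{IC}_u$, where $\mathrm{IC}_u$ is the intersection complex of a Schubert variety. Put $\mathrm{St}(F)=(-t)^{\ell(u)}$ on the Schubert cell of $u$. This function is *harmonic*: its sum vanishes over each line obtained by varying one subspace of a flag. Hence summation against $\mathrm{St}$ kills $\mathrm{IC}_u$ for $u\ne1$. Only the constituents with $u=1$ remain, so
$$\mathcal R_{\mathbf k}(D)=\sum_{x\in Q^\circ_{\mathbf k}\text{ over }D}\mathrm{St}(F^0)\,\Theta(\mathrm{ev}\,x)$$
is a pure function on $\mathbb A_{\mathbf k}$.

### Step 3: the boundary contributes zero

Fix the sheaves, and sum over $F^0,F^1,\dots$ in turn. Suppose we have obtained a harmonic function of $F^{j-1}$.

If $\iota_j$ is injective at $\infty$, then $F^j$ determines $F^{j-1}$, and we obtain a harmonic function of $F^j$. Otherwise $j$ is dropping, and $\iota_jF^j_i=\iota_jF^j_{i-1}$ for some $i\le d_j<d_{j-1}$. Then $F_i^{j-1}$ varies freely along a line, and the sum is zero.

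So only chains that are injective at $\infty$ contribute. For these, $F^0$ is the flag of fibres at $\infty$.

Harmonicity also gives
$$\mathrm{St}(F)=(-1)^{\binom m2}\sum_{F'\text{ opposite to }F}\mathrm{St}(F').$$
Let $F_*$ be the $B_m$-fixed flag. Grouping the $F'$ into Schubert cells and using $B_m$-invariance, we get
$$\mathcal R_{\mathbf k}(D)=(-1)^{\binom m2}\sum_{u\in S_m}(-1)^{\ell(u)}\sum_{\mathcal U_\bullet}\Theta(u\cdot\mathrm{ev}\,\mathcal U_\bullet).\tag{11}$$
The inner sum is over chains above $D$ that are injective at $\infty$ and have $F^0$ opposite to $F_*$.

### Step 4: counting these chains

Let $\mathbf A$ be the adele ring of $\mathbb F(z)$ away from $\infty$, with ring of integers $\hat O$ of volume $1$. Let $N_d$ be the upper unitriangular group of size $d$.

The generic fibres of a chain in (11) are spanned by the first $d_j$ rows of $g_0^{-1}$, for a unique $g_0\in N_m(\mathbb F(z))$ that is regular at $\infty$. By partial fractions, the rational functions regular at $\infty$ form a complement to $z\hat O$ in $\mathbf A$. So these $g_0$ represent $N_m(z\hat O)\backslash N_m(\mathbf A)$.

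By the Iwasawa decomposition, $\mathcal U_j\otimes\hat O$ has as a basis the rows of
$$g_j\,\big[\operatorname{diag}_{i\le d_j}(f_{(i,1)}\cdots f_{(i,j)})\,\big|\,0\big]\,g_0^{-1},$$
for unique monic polynomials $f_s(z)$ and unique $g_j\in N_{d_j}(\hat O)\backslash N_{d_j}(\mathbf A)$. Conversely, such data define a chain exactly when the upper triangular matrices
$$\mathbf y_j=g_j\,\big[\operatorname{diag}_{i\le d_j}(f_{(i,j)})\,\big|\,0\big]\,g_{j-1}^{-1}$$
are integral. In that case $\mathrm{ev}\,\mathcal U_\bullet=(\mathbf y_j(0))_j$, and
$$k_j=\sum_{i\le d_j}\sum_{j'\le j}\deg f_{(i,j')}\quad\text{for all } j,\qquad D_j=\prod_if_{(i,j)}\quad\text{for stationary }j.\tag{12}$$

Write the sum over the $g_j$ as an integral. The volume of $N_m(z\hat O)$ contributes a factor $t^{-\binom m2}$. Starting from $g_h=1$, change variables successively from $g_{j-1}^{-1}$ to the off-diagonal entries of $\mathbf y_j$. This is a bijection because $d_j\ge d_{j-1}-1$. Its Jacobian is $\prod_i|f_{(i,j)}|^{d_{j-1}-i}$, where $|f|=t^{\deg f}$. The new variables range independently over $\hat O$. Hence
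$$\mathcal R_{\mathbf k}(D)=t^{-\binom m2}\sum_{(f_s)\text{ satisfying (12)}}\ \prod_{s=(i,j)}t^{-(d_{j-1}-i)\deg f_s}\cdot\Xi\big((f_s(0))_s\big).\tag{13}$$

### Step 5: the part supported at the origin

Let $o\in\mathbb A_{\mathbf k}$ be the point where every $D_j$ is a power of $z$. Let $\mathrm{sk}$ be the projection of the Grothendieck group onto the span of the simple perverse sheaves supported at $o$. It sends pure functions to pure functions on a point.

In (13), fix $Z$ and the degrees of the $f_s$, and consider the term $\Xi_Z\prod_{s\in Z}\mathbf 1_{f_s(0)=0}$. Write $f_s=zf'_s$ for $s\in Z$, and $f_s=f_s'$ otherwise.

Summing over $f_s'$ for a dropping cell gives the factor $t^{-\deg f'_s}$. Summing over the stationary cells gives the trace of the pushforward of $\bar{\mathbb Q}_\ell$ under the finite map $(f'_s)\mapsto D$, whose source is an affine space.

If that space has positive dimension, the pushforward is a shifted intersection complex of a local system on the image. It then has no constituent supported at a point. So $\mathrm{sk}$ keeps exactly the terms with $f'_s=1$ for every stationary $s$.

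Put $w_j=q\,t^{d_{j-1}-d_{j+1}+m_j(\lambda)}$. For $s=(i,j)$ we have
$$l(s)=d_j-i+\sum_{r=j}^{a_i}m_r(\lambda),\qquad d_{a_i}=i,\qquad d_{a_i+1}=i-1.$$
Therefore $w_jw_{j+1}\cdots w_{a_i}=\zeta_s\,t^{d_{j-1}-i}$. By (12) and (13),
$$\sum_{\mathbf k}w_1^{k_1}\cdots w_h^{k_h}\,\mathrm{sk}(\mathcal R_{\mathbf k})=t^{-\binom m2}\sum_Z\Xi_Z\,\zeta^Z\prod_{s\text{ dropping}}\frac1{1-\zeta_s/t}=t^{-\binom m2}\,\mathcal W_S .$$

Each power of $q$ receives contributions from finitely many $\mathbf k$, and each $\mathrm{sk}(\mathcal R_{\mathbf k})$ is pure by Step 2. So every coefficient of (10) is pure. This proves Theorem C. ∎

## References

- [A] P. Alexandersson, *Counterexamples to flagged LLT and nonsymmetric Macdonald atom positivity*, arXiv:2611.16899.
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BDLM1] O. Blondeau-Fournier, P. Desrosiers, L. Lapointe, P. Mathieu, *Macdonald polynomials in superspace: conjectural definition and positivity conjectures*, arXiv:1112.5188.
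- [BDLM2] O. Blondeau-Fournier, P. Desrosiers, L. Lapointe, P. Mathieu, *Macdonald polynomials in superspace as eigenfunctions of commuting operators*, arXiv:1202.3922.
- [BHMPS] J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger, *Flagged LLT polynomials, nonsymmetric plethysm, and nonsymmetric Macdonald polynomials*, arXiv:2506.09015.
- [BLM] O. Blondeau-Fournier, L. Lapointe, P. Mathieu, *Double Macdonald polynomials as the stable limit of Macdonald superpolynomials*, arXiv:1211.3186.
- [BM] W. Borho, R. MacPherson, *Partial resolutions of nilpotent varieties*, Astérisque 101–102 (1983).
- [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
- [CL] M. Concha, L. Lapointe, *Symmetry and Pieri rules for the bisymmetric Macdonald polynomials*, arXiv:2307.02385.
- [FGT] M. Finkelberg, V. Ginzburg, R. Travkin, *Mirabolic affine Grassmannian and character sheaves*, Selecta Math. 14 (2009).
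- [FL] A. Fu, A. Lascoux, *Non-symmetric Cauchy kernels for the classical groups*, J. Combin. Theory Ser. A 116 (2009).
- [G] L. Gagnon, *A unipotent realization of the chromatic quasisymmetric function*, arXiv:2211.06981.
- [GH] I. Grojnowski, M. Haiman, *Affine Hecke algebras and positivity of LLT and Macdonald polynomials*, preprint, 2007.
- [H] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).
- [HHL] J. Haglund, M. Haiman, N. Loehr, *A combinatorial formula for nonsymmetric Macdonald polynomials*, Amer. J. Math. 130 (2008).
- [K1] F. Knop, *Integrality of two variable Kostka functions*, J. Reine Angew. Math. 482 (1997).
- [K2] F. Knop, *Composition Kostka functions*, arXiv:math/0403072.
- [KL] D. Kazhdan, G. Lusztig, *Schubert varieties and Poincaré duality*, Proc. Sympos. Pure Math. 36 (1980).
- [L] L. Lapointe, *m-Symmetric functions, non-symmetric Macdonald polynomials and positivity conjectures*, arXiv:2206.05177.
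- [La1] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).
- [La2] G. Laumon, *Faisceaux automorphes liés aux séries d'Eisenstein*, Perspect. Math. 10 (1990).
- [LP] L. Lapointe, L. Pena, *A proof of the m-symmetric Macdonald positivity at t = 1*, arXiv:2608.10223.
- [Lu] G. Lusztig, *Green polynomials and singularities of unipotent classes*, Adv. Math. 42 (1981).
- [M] I. G. Macdonald, *Notes on Schubert Polynomials*, LACIM, 1991.
- [Me] A. Mellit, *Poincaré polynomials of character varieties, Macdonald polynomials and affine Springer fibers*, arXiv:1710.04513.
- [RS] V. Reiner, M. Shimozono, *Key polynomials and a flagged Littlewood–Richardson rule*, J. Combin. Theory Ser. A 70 (1995).
- [W] M. Watanabe, *Tensor product of Kraśkiewicz and Pragacz's modules*, arXiv:1410.7981.
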